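\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{problem}{Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}

\title{Testing Bipartiteness with an Optimal Number of Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An unknown graph on $n$ vertices is accessed through an oracle that says whether two given vertices are adjacent. We must decide whether the graph is bipartite, or whether more than $\eps n^2$ edges have to be deleted to make it so. Alon and Krivelevich showed that $\tilde O(\eps^{-2})$ queries suffice. Bogdanov and Trevisan proved in 2004 that adaptive algorithms need $\Omega(\eps^{-3/2})$ queries, and left the gap open.

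We close this gap with a one-sided tester that makes $O(\eps^{-3/2})$ queries on every graph. The tester is a random walk that directs half of its queries to a fixed set of $O(1/\eps)$ representatives. Its analysis rests on two results: a bound on the small signless Laplacian eigenvalues of a graph with no nearly bipartite piece, and a spectral bound on the time a random walk takes to close an odd loop. The same results give a tester for bounded-degree graphs with $O(\sqrt n\,\eps^{-3/2})$ neighbor queries. For constant $\eps$ this matches the $\Omega(\sqrt n)$ lower bound of Goldreich and Ron, with no logarithmic factor.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a simple graph on $n$ vertices whose edges are hidden from us. We may ask an oracle, adaptively, whether a pair of vertices is an edge. We are promised that $G$ is either bipartite or $\eps$-far from bipartite, meaning that more than $\eps n^2$ edges must be deleted to make it bipartite. How many queries does it take to tell which?

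One can read this as a question about clustering. An edge reports that two items belong to different clusters, a non-edge reports nothing, and we want to know whether two clusters explain the reports. It is also one of the first problems studied in graph property testing \cite{GGR}. The standard solution samples $\tilde O(1/\eps)$ vertices and queries every pair among them \cite{AK}. This is nearly optimal for non-adaptive algorithms. For adaptive algorithms the known lower bound is $\Omega(\eps^{-3/2})$ \cite{BT}. To the best of our knowledge, no unconditional upper bound of the form $O(\eps^{-2+c})$, $c>0$, was known for general graphs.

We show that the answer is $\Theta(\eps^{-3/2})$. One ingredient of our tester resembles an idea that Mazumdar and Saha \cite{MS} use for clustering with pairwise queries. Their algorithms keep a small set of representatives and query each new vertex against them. Two vertices can then be related through a shared representative without ever being queried together. We use representatives, which we call \emph{seeds}, inside a random walk. An ordinary walk on a large dense graph almost never revisits a vertex, so it never sees a cycle. A walk that spends half of its queries on $O(1/\eps)$ seeds soon revisits a seed. We prove that it also soon does so after an \emph{odd} number of moves.

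\subsection{Related Work}
Goldreich, Goldwasser and Ron \cite{GGR} gave the first tester, with $\tilde O(\eps^{-3})$ queries. They already classify vertices by their adjacency to a small sample. Alon and Krivelevich \cite{AK} improved the bound to $\tilde O(\eps^{-2})$. Gonen and Ron \cite{GoR} were the first to show that adaptivity helps. They obtained $\tilde O(\eps^{-3/2})$ queries when almost all degrees are $O(\eps n)$, by running random walks inside a sample, and also when almost all degrees are $\Omega(\sqrt\eps\,n)$. Bogdanov and Li \cite{BL} obtained $O(\eps^{-2+c})$ queries for general graphs, assuming a conjecture on random induced subgraphs. We need neither a degree assumption nor that conjecture.

For bounded-degree graphs with neighbor queries, Goldreich and Ron gave a random walk tester with $\sqrt n\cdot\mathrm{poly}(\log n/\eps)$ queries \cite{GR99}, and a lower bound of $\Omega(\sqrt n)$ \cite{GR02}. Fei and Rubinfeld \cite{FR} recently reduced the upper bound to $O(\sqrt n\log n)$ for constant $\eps$.

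Several of our tools have precedents. Peeling off partial two-colorings, and relating them to the signless Laplacian, is the method of Trevisan \cite{T}. Lyons, Morris and Schramm \cite{LMS} bound potentials through the boundaries of their level sets. Observing a walk only on a subset of its states is used in \cite{GR99}. Peres, Sauerwald, Sousi and Stauffer \cite{PSSS} express the intersection time of two walks on a \emph{transitive} chain through a sum of inverse squared eigenvalues. Our Lemma~\ref{lem:loop} is a signed counterpart of their upper bound that does not need transitivity. The schedule of walk lengths is a form of Levin's work investment strategy; see \cite{G}.

\subsection{Results and Techniques}
\begin{problem}[Bipartiteness]
We are given $\eps\in(0,1)$ and oracle access to a simple graph $G$ with $n$ vertices and maximum degree at most $D$. The graph is \emph{$\eps$-far} if more than $\eps Dn$ edges must be deleted to make it bipartite. A \emph{tester} accepts bipartite graphs and rejects $\eps$-far graphs, each with probability at least $2/3$. It is \emph{one-sided} if it never rejects a bipartite graph.
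\begin{itemize}
\item \textbf{Pair queries.} Here $D=n$, and a query $(u,v)$ returns whether $uv\in E$.
\item \textbf{Neighbor queries.} A query $(v,j)$ returns the $j$th neighbor of $v$, or reports that there is none.
\end{itemize}
\end{problem}

\subsubsection{Lower Bounds}
Two known bounds show that our results are optimal. With pair queries, every tester needs $\Omega(\eps^{-3/2})$ queries, and every non-adaptive tester needs $\Omega(\eps^{-2})$, when $\eps$ is small and $n$ is large enough in terms of $\eps$ \cite{BT}. With neighbor queries, every tester needs $\Omega(\sqrt n)$ queries, already for $D=3$ and a small constant $\eps$ \cite{GR02}. Both bounds allow two-sided error.

\subsubsection{Upper Bounds}
All implied constants in this paper are absolute. We have not tried to optimize them.

\begin{theorem}[Pair Queries]\label{thm:pair}
There is a one-sided tester for bipartiteness that makes $O(\eps^{-3/2})$ pair queries. Hence the query complexity of the problem is $\Theta(\eps^{-3/2})$. (Proof in Sec.~\ref{sec:pair}.)
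\end{theorem}

\begin{theorem}[Neighbor Queries]\label{thm:nbr}
For every degree bound $D$, there is a one-sided tester for bipartiteness that makes $O(\sqrt n\,\eps^{-3/2})$ neighbor queries. (Proof in Sec.~\ref{sec:nbr}.)
\end{theorem}

The analysis has three steps. First, an $\eps$-far graph contains an induced subgraph $H$, on $N$ vertices say, in which every partial two-coloring of $k$ vertices leaves at least $dk$ edges monochromatic or half-colored. Here $d=\Omega(\eps D)$. The tester does not know $H$ and never looks for it.

Second, the small eigenvalues $\lambda_j$ of the signless Laplacian of $H$ satisfy $\sum\lambda_j^{-2}=O(N/d^3)$, whatever the degrees are. This is the main technical step, and the source of the exponent $3/2$. Sparse parts of $H$ are handled as in Cheeger's inequality. In dense parts that inequality is too weak. There we use the fact that a function of low energy must take nearly the same value on many vertices.

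Third, a stationary walk closes an odd loop in time proportional to the Frobenius norm of its signed Green's function. We apply this to the walk observed only on seeds that lie in $H$. The second step bounds the norm, and the edges outside $H$ cannot spoil that bound.

\section{Organization of the remaining paper}
Section~\ref{sec:tool} collects definitions and basic lemmas. Section~\ref{sec:eig} proves the eigenvalue bound. Section~\ref{sec:loop} gives a search procedure for odd loops in a general reversible walk. Sections~\ref{sec:pair} and~\ref{sec:nbr} apply these results to the two oracles.

\section{Spectral and Random Walk Toolbox}\label{sec:tool}
We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm. If $0\preceq M_1\preceq M_2$, then $\|M_1\|_F\le\|M_2\|_F$, by monotonicity of eigenvalues.

\begin{definition}[Frustration]
Let $H$ be a simple graph on a nonempty set $U$, and let $\chi:U\to\{-1,0,1\}$. An edge $uv$ is \emph{bad} for $\chi$ if $\chi(u)+\chi(v)\neq0$. For $d>0$, the graph $H$ is \emph{$d$-frustrated} if every $\chi$ has at least $d\,|\supp\chi|$ bad edges.
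\end{definition}

Let $A$ be the adjacency matrix of $H$, let $\Delta$ be its diagonal degree matrix, and let $L=\Delta+A$ be its signless Laplacian. Thus
\[
f^\top Lf=\sum_{uv\in E(H)}(f(u)+f(v))^2 .
\]
A $d$-frustrated graph has minimum degree at least $d$. It has no bipartite component, so $L$ is positive definite.

\begin{lemma}[Peeling]\label{lem:peel}
If $G$ is $\eps$-far, then there is a nonempty $U\subseteq V$ such that $G[U]$ is $hD$-frustrated, where
\[
\eta=|U|/n\qquad\text{and}\qquad h=\tfrac{\eps}{4}\,\eta^{-3/4}.
\]
\end{lemma}
\begin{proof}
Put $d(j)=\frac{\eps D}{4}(n/j)^{3/4}$ and start with $U=V$. If $G[U]$ is not $d(|U|)$-frustrated, take a $\chi$ that shows this, delete its bad edges, and remove its support from $U$. The removed set is nonempty, properly two-colored, and no longer joined to $U$. Repeat.

Suppose that $U$ becomes empty. Then we have made $G$ bipartite. Since $d(j)$ is decreasing, we have deleted at most $\sum_{j=1}^n d(j)\le\eps Dn$ edges, a contradiction.
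\end{proof}

\begin{lemma}\label{lem:res}
For $\lambda>0$, every row and column of $R_\lambda=\lambda(L+\lambda I)^{-1}$ has $\ell_1$ norm at most $1$.
\end{lemma}
\begin{proof}
If $|f|$ is largest at $u$, then $|((L+\lambda I)f)(u)|\ge\lambda|f(u)|$. Hence $R_\lambda$ is a contraction in $\ell_\infty$, which is the claim for rows. The matrix is symmetric.
\end{proof}

\begin{definition}[Walks and odd loops]
A \emph{walk} is a finite Markov chain $(X_t)$ whose transition matrix $P$ is reversible with respect to a positive distribution $\nu$. It need not be irreducible. A \emph{move} is a step that changes the state. An \emph{odd loop} is a stretch of the walk that starts and ends at the same state and contains an odd number of moves. The \emph{energy} of a function on the states is
\[
\cE(f)=\sum_{\{x,y\}:\,x\ne y}\nu(x)P(x,y)\,(f(x)+f(y))^2 .
\]
\end{definition}

Call a nonempty set $W$ of states \emph{admissible} if $\nu$ takes a constant value $\nu_0$ on $W$ and $P(x,x)\ge1/2$ for all $x\in W$. For $x,y\in W$, let $Q_0(x,y)$ be the probability that the walk from $x$ makes its next visit to $W$, at a time $t\ge1$, at $y$ and after an even number of moves. Define $Q_1$ in the same way for an odd number of moves. Both matrices are symmetric, by reversing paths. Put
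\[
Q=Q_0+Q_1,\qquad S=Q_0-Q_1 .
\]
Then $Q$ is the transition matrix of the \emph{induced chain} on $W$. Since $Q_0(x,x)\ge1/2$, both $Q$ and $S$ are diagonally dominant with nonnegative diagonal, and their eigenvalues lie in $[0,1]$. Define
\[
\Gamma(W)=\|(I-S)^{-1}\|_F ,
\]
with $\Gamma(W)=\infty$ if $I-S$ is singular. Note that $\Gamma(W)\ge1$.

\begin{lemma}[Comparison]\label{lem:comp}
Let $W$ be admissible, and let $M\succeq0$ be a matrix indexed by $W$. Suppose that for all $a\in\R^W$ and all functions $f$ on the states,
\[
\Big(\sum_{x\in W}a_xf(x)\Big)^2\le (a^\top Ma)\,\frac{\cE(f)}{\nu_0}.
\]
Then $\Gamma(W)\le\|M\|_F$.
\end{lemma}
\begin{proof}
Let $\tilde P$ be $P$ with its off-diagonal entries negated, so that $\cE(f)=\sum_x\nu(x)f(x)\,(f-\tilde Pf)(x)$. Given $\varphi\in\R^W$, let $\tau\ge0$ be the first time in $W$, and put
\[
f(z)=\E\big[(-1)^{\text{number of moves up to }\tau}\,\varphi(X_\tau)\,\mathbf 1_{\tau<\infty}\;\big|\;X_0=z\big].
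\]
Outside $W$ we have $\tilde Pf=f$. On $W$ we have $f=\varphi$ and $\tilde Pf=S\varphi$. Hence $\cE(f)=\nu_0\,\varphi^\top(I-S)\varphi$, and the hypothesis gives
\[
(a^\top\varphi)^2\le(a^\top Ma)\,\varphi^\top(I-S)\varphi .
\]
Taking $a=\varphi$ shows that $I-S$ is invertible. Taking $\varphi=(I-S)^{-1}a$ then shows that $(I-S)^{-1}\preceq M$.
\end{proof}

We also use a standard form of Kac's return time formula.

\begin{lemma}\label{lem:kac}
Let $X_0\sim\nu$, let $W$ be admissible, and let $\rho$ be the time of the $T$th visit to $W$ after time $0$. Then $\E[\rho\,\mathbf 1_{X_0\in W}]\le T$.
\end{lemma}
\begin{proof}
The induced chain preserves the uniform distribution on $W$, so it suffices to treat $T=1$. The expectation is then $\sum_{t\ge0}\Pr(X_0\in W,\ X_1,\dots,X_t\notin W)$. By reversibility, the $t$th term is the probability that the walk is in $W$ for the first time at time $t$. These probabilities sum to at most $1$.
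\end{proof}

\section{Small Eigenvalues of a Frustrated Graph}\label{sec:eig}
Throughout this section $H$ is a $d$-frustrated graph on $N$ vertices. Its signless Laplacian $L$ has eigenvalues $\lambda_j$ and orthonormal eigenvectors $\psi_j$. Our goal is the following bound.

\begin{theorem}\label{thm:eig}
$\displaystyle\sum_{j:\,\lambda_j\le d/2}\lambda_j^{-2}=O(N/d^3)$.
\end{theorem}

\subsection{An Inequality for One Function}
The \emph{core number} $\kappa(v)$ is the largest $k$ such that $v$ lies in a subgraph of minimum degree at least $k$. Fix $\alpha>0$. A vertex is \emph{heavy} if $\kappa(v)\ge\alpha$, and an edge is \emph{light} if at least one of its endpoints is not heavy. We use two facts.
\begin{itemize}
\item[(a)] A heavy vertex $v$ has at least $\kappa(v)$ heavy neighbors.
\item[(b)] Any set of $r$ vertices spans at most $\alpha r$ light edges.
\end{itemize}
Fact (a) follows from the definition. For (b), repeatedly delete from $H$ a vertex of degree less than $\alpha$. Exactly the heavy vertices survive. Charge each light edge to the endpoint that is deleted first.

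\begin{lemma}\label{lem:one}
Let $C=10^5$. For every $\alpha\ge d$ and every function $g$ on the vertices,
\[
d\,\|g\|^2\le C\Big(\frac{\alpha}{d}\,g^\top Lg+\|Lg\|_1\sum_{v:\,\kappa(v)\ge\alpha}\frac{|g(v)|}{\kappa(v)}\Big).
\]
\end{lemma}
\begin{proof}
Call $|g(v)|$ the \emph{height} of $v$. We say that $v$ lies in an interval if its height does. The \emph{weight} $\omega(J)$ of an interval $J$ is the sum of $1/\kappa(v)$ over the heavy vertices in $J$. For $\theta>0$ put $\chi_\theta(v)=\sign(g(v))\,\mathbf 1_{|g(v)|\ge\theta}$, and
\[
e(\theta)=\chi_\theta^\top Lg=\sum_{uv\in E(H)}(\chi_\theta(u)+\chi_\theta(v))(g(u)+g(v)),\qquad E(J)=\int_Je(\theta)\,d\theta .
\]
Only bad edges contribute to $e(\theta)$. A bad edge with both heights at least $\theta$ contributes at least $4\theta$. A bad edge with $|g(v)|<\theta\le|g(u)|$ contributes at least $|g(u)|-|g(v)|$, and we say that it \emph{crosses} $\theta$. Since $\int_0^\infty\chi_\theta\,d\theta=g$, we have
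\begin{equation}\label{eq:e}
0\le e(\theta)\le\|Lg\|_1,\qquad E((0,\infty))=g^\top Lg .
\end{equation}

\begin{claim}\label{cl:dense}
Let $J\subset(0,\infty)$ be an interval of length $3\tau$ with $\omega(J)\le1/4$. If its middle third $J_0$ contains $r$ heavy vertices, then $E(J)\ge r^2\tau^2/2$.
\end{claim}
To prove the claim, assume $r\ge1$. Let $J_i\subseteq J$ be $J_0$ extended by $\tau(1-2^{-i})$ on each side, and let $r_i$ be the number of heavy vertices in $J_i$. Since $H$ is finite, there is a first $i\ge0$ with $r_{i+1}<2r_i$. For this $i$ we have $r_i\ge2^ir$.

By the Cauchy--Schwarz inequality, the core numbers of the heavy vertices in $J_i$ sum to at least $r_i^2/\omega(J)\ge4r_i^2$. By (a), at least $4r_i^2-r_ir_{i+1}\ge2r_i^2$ edges lead from $J_i$ to vertices outside $J_{i+1}$. Each of them crosses all thresholds in a subinterval of $J$ of length $\tau2^{-i-1}$, and contributes at least $\tau2^{-i-1}$ at each of these thresholds. Therefore $E(J)\ge2r_i^2\tau^24^{-i-1}\ge r^2\tau^2/2$, as claimed.

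\medskip
Now fix a band $[a,2a)$ with $a>0$. Write $\omega_a=\omega([a,2a))$ and $E_a=E([a,2a))$. Let $n_a$ be the number of vertices in the band, and let $k_a$ be the number of vertices of height at least $2a$. Let $\ell(\theta)$ count the light edges that cross $\theta$ and have both endpoints in the band. By (b) there are at most $\alpha n_a$ light edges inside the band, and their squared height differences sum to at most $E_a$. Hence
\begin{equation}\label{eq:light}
\int_a^{2a}\ell(\theta)\,d\theta\le\sqrt{\alpha n_aE_a}.
\end{equation}

Split the band into $q=\lfloor8\omega_a\rfloor+1$ disjoint intervals of length $3\tau=a/q$. At least $q/2$ of them have weight at most $1/4$. Let $J$ be one of these, with $J_0$ and $r$ as in the claim. Let $\theta$ lie in the middle third of $J_0$.

The coloring $\chi_\theta$ has at least $dk_a$ bad edges. At most $3e(\theta)/\tau$ of them contribute $\tau/3$ or more to $e(\theta)$. Each of the others crosses $\theta$ and has both endpoints in $J_0$. Among these, at most $r^2/2$ join two heavy vertices, and at most $\ell(\theta)$ are light. By Claim~\ref{cl:dense},
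\[
dk_a\le\frac{3e(\theta)}{\tau}+\frac{E(J)}{\tau^2}+\ell(\theta).
\]
Averaging over the allowed $\theta$, which form an interval of length $\tau/3$, and multiplying by $\tau$, we get
\[
dk_a\tau\le\frac{10E(J)}{\tau}+3\int_J\ell(\theta)\,d\theta .
\]
Sum over the at least $q/2$ choices of $J$, multiply by $6a$, and use \eqref{eq:light}:
\[
d\,k_aa^2\le180(1+8\omega_a)E_a+18\sqrt{\alpha\,n_aa^2\,E_a}.
\]

Finally, sum over $a=2^i$ with $i\in\mathbb Z$. We have $\sum_ak_aa^2\ge\|g\|^2/16$ and $\sum_an_aa^2\le\|g\|^2$. By \eqref{eq:e}, $\sum_aE_a=g^\top Lg$ and $\omega_aE_a\le\|Lg\|_1\,a\,\omega_a$. Thus
\[
\frac{d}{16}\|g\|^2\le180\,g^\top Lg+1440\,\|Lg\|_1\sum_{v\text{ heavy}}\frac{|g(v)|}{\kappa(v)}+18\,\|g\|\sqrt{\alpha\,g^\top Lg}.
\]
The last term is at most $\frac d{32}\|g\|^2+2592\frac\alpha d\,g^\top Lg$. Since $\alpha\ge d$, the lemma follows.
\end{proof}

\subsection{Summing over All Scales}
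We apply Lemma~\ref{lem:one} to the columns of a squared resolvent, at every scale $\lambda$. We first multiply by a matrix $\Phi$ that suppresses the many large eigenvalues of $L$ and has bounded $\ell_1$ norms.

\begin{proof}[Proof of Theorem \ref{thm:eig}]
Define the symmetric matrix
\[
\Phi=d(L+dI)^{-1}-d(\Delta+dI)^{-1}=-R_d\,A(\Delta+dI)^{-1},
\]
and put $\phi_j=\|\Phi\psi_j\|^2$. By Lemma~\ref{lem:res}, the rows and columns of $\Phi$ have $\ell_1$ norm at most $2$. Since $R_d$ has operator norm at most $1$,
\begin{equation}\label{eq:phi}
\sum_j\phi_j=\|\Phi\|_F^2\le\sum_v\frac{\deg v}{(\deg v+d)^2}\le\frac Nd .
\end{equation}
All degrees are at least $d$. So if $\lambda_j\le d/2$, then $\psi_j^\top\Phi\psi_j\ge\frac23-\frac12$, and $\phi_j\ge1/36$. It therefore suffices to prove that $\sum_j\phi_j/\lambda_j^2=O(N/d^3)$.

Let $c=1/(32C)$. Split this sum as $\Sigma_0+\Sigma_1$, where $\Sigma_0$ has the terms with $\lambda_j\le cd$. By \eqref{eq:phi}, $\Sigma_1\le N/(c^2d^3)$.

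For $0<\lambda\le cd$, put $F=R_\lambda^2\Phi$ and $\alpha=cd^2/\lambda\ge d$. Every row of $F$ has $\ell_1$ norm at most $2$. Since $LR_\lambda=\lambda(I-R_\lambda)$, every column $g$ of $F$ has $\|Lg\|_1\le4\lambda$. Summing Lemma~\ref{lem:one} over the columns gives
\[
d\sum_j\frac{\phi_j\lambda^4}{(\lambda+\lambda_j)^4}
\le\frac{Ccd}{\lambda}\sum_j\frac{\phi_j\lambda_j\lambda^4}{(\lambda+\lambda_j)^4}
+8C\lambda\sum_{v:\,\kappa(v)\ge cd^2/\lambda}\frac1{\kappa(v)} .
\]
Divide by $d\lambda^3$ and integrate over $\lambda\in(0,cd]$. For the three terms we use, respectively,
\[
\int_0^{\lambda_j}\frac{\lambda\,\mathrm d\lambda}{(\lambda+\lambda_j)^4}\ge\frac1{32\lambda_j^2},\qquad
\int_0^\infty\frac{\lambda_j\,\mathrm d\lambda}{(\lambda+\lambda_j)^4}=\frac1{3\lambda_j^2},\qquad
\int_{cd^2/\kappa(v)}^\infty\frac{\mathrm d\lambda}{\lambda^2\kappa(v)}=\frac1{cd^2}.
\]
The core numbers cancel in the last integral, and we obtain
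\[
\frac{\Sigma_0}{32}\le\frac{\Sigma_0+\Sigma_1}{96}+\frac{8CN}{cd^3}.
\]
Hence $\Sigma_0=O(N/d^3)$.
\end{proof}

\section{Finding an Odd Loop}\label{sec:loop}
In this section the walk is arbitrary. Let $c_0=1/5760$.

\subsection{Starting inside the Set}
\begin{lemma}\label{lem:loop}
Let $W$ be admissible with $\Gamma=\Gamma(W)<\infty$, and let $T\ge6\Gamma$ be an integer. Start the walk at a uniformly random state of $W$. With probability at least $c_0$, it completes an odd loop by its $T$th return to $W$.
\end{lemma}
\begin{proof}
Let $k=|W|$ and $\beta=\Gamma^2/k\ge1$. We have $\Gamma^2=\tr(I-S)^{-2}=\sum_x\sum_{u\ge0}(u+1)S^u(x,x)$, and all terms are nonnegative. Hence the set
\[
W_0=\Big\{x\in W:\ \sum_{u\ge0}(u+1)S^u(x,x)\le2\beta\Big\}
\]
has at least $k/2$ elements.

Put $b_t(x)=\sum_{u=0}^t(u+1)Q^u(x,x)$. Since $Q$ is stochastic and positive semidefinite, $Q^u(x,x)$ is nonincreasing in $u$ and at least $1/k$. So $b_t(x)/\binom{t+2}2$ is also nonincreasing and at least $1/k$. In particular, $b_t(x)\le3b_{t-1}(x)$ and $b_{2t}(x)\le4b_t(x)$. Let $t_x\ge1$ be the least $t$ with $b_t(x)\ge4\beta$. Then
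\begin{equation}\label{eq:b}
4\beta\le b_{t_x}(x)\le12\beta,\qquad b_{2t_x}(x)\le48\beta,\qquad t_x<3\Gamma .
\end{equation}
The last bound holds because $t_x^2/(2k)\le b_{t_x-1}(x)<4\beta$.

Index the stationary induced chain as $(Y_t)$ with $|t|\le\lfloor3\Gamma\rfloor$. Let $Z$ count the triples $(x,i,j)$ such that $x\in W_0$, $i,j\ge0$, $i+j\le t_x$, $Y_{-i}=Y_j=x$, and the walk makes an odd number of moves between these two visits. If $Z>0$, there is an odd loop. We have
\[
\E Z=\frac1k\sum_{x\in W_0}\sum_{u=0}^{t_x}(u+1)\,\frac{Q^u(x,x)-S^u(x,x)}2\ge\frac\beta2 .
\]
To bound $\E Z^2$, drop the parity conditions and sum over pairs of triples $(x,i,j)$ and $(y,i',j')$. At the cost of a factor $2$, assume that $r=i-i'\ge0$. Put $r'=|j-j'|$ and $u=i'+\min\{j,j'\}$. In each of the two cases below, at most $u+1$ choices of times give the same $(r,u,r')$.

\medskip\noindent\emph{Case 1: $j\ge j'$.} The visits occur in the order $x,y,y,x$, and have probability $\frac1kQ^r(x,y)Q^u(y,y)Q^{r'}(y,x)$. Here $u\le t_y$ and $r+r'\le t_x$. Sum over $u$ using \eqref{eq:b}, and then over $y$. The total is at most
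\[
\frac{12\beta}k\sum_x\sum_{r+r'\le t_x}Q^{r+r'}(x,x)\le144\beta^2 .
\]

\noindent\emph{Case 2: $j<j'$.} The order is $x,y,x,y$, and the probability is $\frac1kQ^r(x,y)Q^u(y,x)Q^{r'}(x,y)$. Here $u\le\min\{t_x,t_y\}$, $r\le t_x$ and $r'\le t_y$. Since $Q^u\succeq0$, we have $Q^u(y,x)\le\frac12(Q^u(x,x)+Q^u(y,y))$. So the sum over $u$, with multiplicity, is again at most $12\beta$. Put $\gamma_x(y)=\sum_{r\le t_x}Q^r(x,y)$. The total is at most
\[
\frac{12\beta}k\sum_{x,y}\gamma_x(y)\gamma_y(x)\le\frac{12\beta}k\sum_{x,y}\gamma_x(y)^2\le\frac{12\beta}k\sum_xb_{2t_x}(x)\le576\beta^2 .
\]

Therefore $\E Z^2\le1440\beta^2$, and $\Pr(Z>0)\ge(\E Z)^2/\E Z^2\ge c_0$.
\end{proof}

\subsection{Starting from the Stationary Distribution}
The tester does not know $W$, so it cannot start there. It also does not know how many steps separate the visits to $W$. Algorithm~\ref{alg:search} therefore tries many lengths. Its total number of steps is at most $3B\sum_{j\ge0}((j+1)^{-2}+2^{-j})<11B$.

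\begin{algorithm}[h]
\caption{Odd-Loop Search. Input: a walk $(P,\nu)$ and a power of two $B$}\label{alg:search}
\begin{algorithmic}[1]
\For{$j=0,1,\dots,\log_2B$}
\State Run $\lceil2^j/(j+1)^2\rceil$ independent walks from $\nu$, each for $3B/2^j$ steps.
\EndFor
\State Reject if one of the walks contains an odd loop. Otherwise accept.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:search}
There is an absolute constant $c_1>0$ with the following property. If some admissible set $W$ satisfies $\Gamma(W)\le\frac{c_0}7B\,\nu(W)^{5/4}$, then Algorithm~\ref{alg:search} rejects with probability at least $c_1$.
\end{lemma}
\begin{proof}
Let $w=\nu(W)$ and $T=\lfloor c_0Bw^{5/4}\rfloor$. Since $\Gamma(W)\ge1$, we have $T\ge6\Gamma(W)$ and $T\ge c_0Bw^{5/4}/2$.

Consider an infinite stationary walk. If $X_t\in W$, let $t+\rho_t$ be the time of the $T$th later visit to $W$. Call $t$ \emph{good} if $X_t\in W$, $\rho_t<2B$, and the interval $[t,t+\rho_t]$ contains an odd loop. By Lemmas~\ref{lem:loop} and~\ref{lem:kac} and Markov's inequality,
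\[
\Pr(t\text{ is good})\ge c_0w-\frac T{2B}\ge\frac{c_0w}2 .
\]
Put $B_j=B/2^j$. A good time has \emph{type} $j$ if $B_j\le\rho_t<2B_j$. Since $T\le\rho_t<2B$, each type that occurs satisfies $0\le j\le\log_2B$ and $2^j<2B/T<2^{15}w^{-5/4}$. Let $q_j$ be the probability that a given time is good and of type $j$.

The window $\{0,\dots,B_j-1\}$ contains at most $T$ good times of type $j$. Indeed, after the first of them, the $T$th later visit to $W$ falls outside the window. The expected number of such times is $B_jq_j$, so there is at least one with probability at least $B_jq_j/T$. In that event the walk completes an odd loop within $3B_j$ steps.

The probabilities that the individual walks of Algorithm~\ref{alg:search} contain an odd loop therefore sum to at least
\[
\sum_j\frac{2^j}{(j+1)^2}\cdot\frac{B_jq_j}T
\ \ge\ \frac BT\cdot\frac{c_0w/2}{(16+\frac54\log_2\frac1w)^2}
\ \ge\ \frac{w^{-1/4}}{2\,(16+\frac54\log_2\frac1w)^2}.
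\]
The last expression has a positive infimum $c'$ over $0<w\le1$. The walks are independent, so we may take $c_1=1-e^{-c'}$.
\end{proof}

\section{Bipartiteness with Pair Queries}\label{sec:pair}
Let $m=\lceil256/\eps\rceil$, and draw $s_1,\dots,s_m$ independently and uniformly from $V$. This costs no queries. The state space is the disjoint union of $V$ and $\{1,\dots,m\}$. An ordinary state $v\in V$ is located at the vertex $v$, and a \emph{seed} $i$ is located at $s_i$. Put
\[
\nu(v)=\frac1{2n},\qquad\nu(i)=\frac1{2m}.
\]
Algorithm~\ref{alg:step} describes one step of the walk, which uses at most one query. For $x\ne y$, the quantity $\nu(x)P(x,y)$ equals $\nu(x)\nu(y)$ if the move is allowed and $0$ otherwise. So the walk is reversible.

\begin{algorithm}[h]
\caption{One Step of the Seeded Walk. Input: the current state $x$}\label{alg:step}
\begin{algorithmic}[1]
\State Draw a state $y$ from $\nu$.
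\If{$x$ and $y$ are both seeds}
\State Stay at $x$.
\Else
\State Query the locations of $x$ and $y$. Move to $y$ if they are adjacent, and otherwise stay at $x$.
\EndIf
\end{algorithmic}
\end{algorithm}

The tester draws the seeds and runs Algorithm~\ref{alg:search} on this walk, with a budget $B=\Theta(\eps^{-3/2})$ fixed below. It repeats this a constant number of times with fresh seeds, and rejects if any run rejects.

To analyze the seeds we need a version of Theorem~\ref{thm:eig} that is averaged over neighborhoods.

\begin{lemma}\label{lem:K}
Let $H$ be a $d$-frustrated graph on $N$ vertices. Let $\mu_x$ be the uniform probability vector on the neighbors of $x$ in $H$, and put $K(x,y)=\mu_x^\top L^{-1}\mu_y$. Then $K\succeq0$, $\tr K=O(N/d^2)$, and $\|K\|_F^2=O(N/d^3)$.
\end{lemma}
\begin{proof}
The matrix with rows $\mu_x^\top$ is $\Pi=\Delta^{-1}A=\Delta^{-1}L-I$, and $K=\Pi L^{-1}\Pi^\top\succeq0$. Put $p_j=\|\Pi\psi_j\|^2$. Then $\sum_jp_j=\|\Pi\|_F^2=\sum_x1/\deg x\le N/d$. If $\lambda_j\le d/2$, then $p_j\le(1+\lambda_j/d)^2\le9/4$. By Theorem~\ref{thm:eig},
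\[
\|\Pi L^{-1}\|_F^2=\sum_j\frac{p_j}{\lambda_j^2}\le\frac94\sum_{\lambda_j\le d/2}\frac1{\lambda_j^2}+\frac{4N}{d^3}=O(N/d^3).
\]
The Cauchy--Schwarz inequality now gives $\tr K=\sum_jp_j/\lambda_j=O(N/d^2)$. Finally, $K=\Pi\Delta^{-1}-\Pi L^{-1}$, and $\|\Pi\Delta^{-1}\|_F^2\le N/d^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Every move crosses an edge of $G$. An odd loop thus gives a closed walk of odd length in $G$, so a bipartite graph is never rejected.

Suppose that $G$ is $\eps$-far. Take $U,\eta,h$ from Lemma~\ref{lem:peel}, and put $H=G[U]$, $N=\eta n$ and $d=hn$. The minimum degree of $H$ is at least $d$, so $\eta\ge h\ge\eps/4$. Let $K$ be as in Lemma~\ref{lem:K}, and let
\[
U'=\{x\in U:\ K(x,x)\le2\tr K/N\},\qquad W=\{i:\ s_i\in U'\}.
\]
The set $U'$ does not depend on the seeds. It has at least $N/2$ elements, and $K(x,x)=O(d^{-2})$ on it. If $W$ is nonempty, it is admissible with $\nu_0=1/(2m)$.

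\medskip\noindent\emph{Bounding $\Gamma(W)$.}
Let $f$ be a function on the states, and let $f_U$ be its restriction to the ordinary states in $U$. For $i\in W$ put $\delta_i=f(i)+\mu_{s_i}^\top f_U$. In the energy, keep only the edges of $H$ and the pairs that join a seed $i\in W$ to a neighbor of $s_i$ in $H$. Each such seed has at least $hn$ of these neighbors, so by convexity
\[
\cE(f)\ge\frac1{4n^2}\,f_U^\top Lf_U+\frac h{4m}\,\|\delta\|^2 .
\]
For $a\in\R^W$, let $z=\sum_ia_i\mu_{s_i}$. Then $\sum_ia_if(i)=a^\top\delta-z^\top f_U$. Also $z^\top L^{-1}z=a^\top K_Wa$, where $K_W(i,j)=K(s_i,s_j)$. By the Cauchy--Schwarz inequality,
\[
\Big(\sum_{i\in W}a_if(i)\Big)^2\le\Big(\frac{4m}h\|a\|^2+4n^2a^\top K_Wa\Big)\,\cE(f).
\]
Lemma~\ref{lem:comp} gives $\Gamma(W)\le\|M\|_F$ for $M=\frac2hI+\frac{2n^2}mK_W$.

\medskip\noindent\emph{Averaging over the seeds.}
Treat the diagonal and off-diagonal entries of $K_W$ separately. By Lemma~\ref{lem:K},
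\[
\E\|K_W\|_F^2\le\eta m\cdot O(d^{-4})+\frac{m^2}{n^2}\|K\|_F^2
=O\Big(\frac{\eta m}{h^4n^4}+\frac{\eta m^2}{h^3n^4}\Big).
\]
Now use $m=\Theta(1/\eps)$ and $h=\frac\eps4\eta^{-3/4}\ge\frac\eps4$:
\[
\E\|M\|_F^2=O\Big(\frac{\eta m}{h^2}+\frac\eta{mh^4}+\frac\eta{h^3}\Big)=O\Big(\frac\eta{\eps h^2}\Big)=O(\eta^{5/2}\eps^{-3}).
\]
By Markov's inequality, $\|M\|_F=O(\eta^{5/4}\eps^{-3/2})$ with probability at least $7/8$. The size of $W$ is binomial with mean at least $\eta m/2\ge32$. By Chebyshev's inequality, with probability at least $7/8$ it is at least $\eta m/4$, and then $\nu(W)\ge\eta/8$. Hence, with probability at least $3/4$, the set $W$ is admissible and
\[
\Gamma(W)\le C'\eps^{-3/2}\,\nu(W)^{5/4}
\]
for an absolute constant $C'$.

\medskip\noindent\emph{Query complexity.}
Let $B$ be the least power of two that is at least $7C'\eps^{-3/2}/c_0$. By Lemma~\ref{lem:search}, one run rejects with probability at least $3c_1/4$. So $\lceil2/c_1\rceil$ independent runs reject with probability at least $1-e^{-3/2}>2/3$. Together they make at most $11B\lceil2/c_1\rceil=O(\eps^{-3/2})$ queries. The matching lower bound is that of \cite{BT}.
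\end{proof}

\section{Bipartiteness with Neighbor Queries}\label{sec:nbr}
Here no seeds are needed. The state space is $V$, and $\nu$ is uniform. At a vertex $v$, draw $j$ uniformly from $\{1,\dots,2D\}$. Move to the $j$th neighbor of $v$ if there is one, and otherwise stay. This walk is symmetric, stays with probability at least $1/2$, and uses at most one query per step.

\begin{proof}[Proof of Theorem \ref{thm:nbr}]
Run Algorithm~\ref{alg:search} on this walk $\lceil2/c_1\rceil$ times, and reject if any run rejects. As before, a bipartite graph is never rejected.

Suppose that $G$ is $\eps$-far. Take $U,\eta,h$ from Lemma~\ref{lem:peel}, and put $N=\eta n$ and $d=hD$. Then $d\le D$, since $G[U]$ has minimum degree at least $d$. The set $U$ is admissible, with $\nu_0=1/n$ and $\nu(U)=\eta$. If $L$ is the signless Laplacian of $G[U]$, then $\cE(f)\ge f_U^\top Lf_U/(2Dn)$. By the Cauchy--Schwarz inequality, Lemma~\ref{lem:comp} applies with $M=2DL^{-1}$. Theorem~\ref{thm:eig} gives
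\[
\Gamma(U)^2\le4D^2\sum_j\lambda_j^{-2}=O\Big(\frac{D^2N}{d^3}+\frac{D^2N}{d^2}\Big)=O\Big(\frac N{h^3}\Big)=O(n\,\eta^{13/4}\eps^{-3}).
\]
Thus $\Gamma(U)=O(\sqrt n\,\eps^{-3/2})\cdot\nu(U)^{5/4}$, and Lemma~\ref{lem:search} applies with a budget $B=O(\sqrt n\,\eps^{-3/2})$. The tester rejects with probability at least $1-e^{-2}>2/3$ and makes $O(B)$ queries.
\end{proof}

\end{document}
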